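# Hyperbolicity of renormalization for the critical almost Mathieu operator and related skew products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the golden mean renormalizations of the self-dual almost Mathieu map converge to an orbit of period 3 at the top of the spectrum, and of period 6 at energy zero. The scaling constants are determined exactly. These results follow from a global theorem for every quadratic irrational frequency: modulo analytic conjugacy, the critical skew products of acceleration one form a compact hyperbolic set for renormalization, and its stable manifolds are classified by the rotation number. No computer estimates are used.

## 1. Introduction

The quasiperiodic Schrödinger equation $u_{n+1}+u_{n-1}+V(x+n\alpha)u_n=Eu_n$ is solved by iterating the skew-product map
$$G(x,y)=(x+\alpha,A(x)y),\qquad A(x)=\begin{bmatrix}E-V(x)&-1\\1&0\end{bmatrix},$$
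abbreviated $G=(\alpha,A)$. The almost Mathieu (AM) potential is $V(x)=2\lambda\cos(2\pi(x+\xi))$. In the self-dual case $\lambda=1$, we denote the spectrum by $\Sigma$ and its maximum by $E_*$. Let $P_E$ be the pair $((1,\mathbf 1),G)$ for $\lambda=1$ and $\xi=\alpha/2$. Its two maps commute. They are also *reversible*, that is, conjugate to their inverses by $(x,y)\mapsto(-x,Sy)$. Here and below,
$$S=\begin{bmatrix}0&1\\1&0\end{bmatrix},\qquad D=\begin{bmatrix}1&0\\0&-1\end{bmatrix},\qquad J=SD,\qquad \phi=\frac{1+\sqrt5}2 .$$

For $\alpha=\alpha_*=1/\phi$, Koch [14] studied the renormalization transformation
$$\mathfrak R(F,G)=\bigl(\Lambda^{-1}G\Lambda,\ \Lambda^{-1}FG^{-1}\Lambda\bigr),\qquad \Lambda(x,y)=(\alpha_*x,Se^{\sigma_1S}y).$$
The number $\sigma_1$ is fixed by a normalization. We choose it so that the matrix parts $A,B$ of the new pair minimize $\int_0^1(\|A\|^2+\|B\|^2)\,dx$, with the Hilbert–Schmidt norm. Other conditions, such as the pointwise one in [14], change the iterates only by conjugation with matrices $e^{sS}$. The scaling in $\mathfrak R^j$ has a matrix part $S^je^{\sigma_jS}$.

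The main theorem of [14] is a computer-assisted construction of a fixed point of $\mathfrak R^3$ with $e^{\sigma_3}=1.70001577588\ldots$. Its relation to the AM operator was supported only numerically. Koch and Kocić [15] showed that this fixed point is entire. They conjectured exact values for its scaling constants, and the existence of infinitely many periodic orbits. In [17], Koch constructed a fixed point of $\mathfrak R^6$ and conjectured universal scaling at every rational rotation number. He proved convergence in a one-parameter setting that is restricted by a symmetry. Scalar and supercritical analogues are treated in [16,18].

Our first two results are the following.

**Theorem 1.1.** *Let $\alpha=\alpha_*$. The pairs $\mathfrak R^{3n}(P_{E_*})$ converge exponentially fast, uniformly on compact subsets of $\mathbb C$, to a fixed point $P_*$ of $\mathfrak R^3$. The two maps of $P_*$ commute, are reversible, and have non-constant entire matrix parts. The scaling factor is*
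$$e^{\sigma_3(P_*)}=\sqrt{\phi+\sqrt\phi}=1.70001577588\ldots$$

**Theorem 1.2.** *Let $\alpha=\alpha_*$. In the same sense, $\mathfrak R^{6n}(P_0)$ converges to a fixed point of $\mathfrak R^6$, for which $\cosh 2\sigma_6=\phi^3$. Furthermore, $\mathfrak R$ has infinitely many periodic orbits of commuting, reversible, non-constant entire pairs, each of which attracts some $P_E$.*

Both are derived from a description of renormalization at all energies. Let $\alpha\in(0,1)$ be any quadratic irrational, and put $\Gamma=\mathbb Z+\alpha\mathbb Z$. Fix $\epsilon\in(0,1)$ with $\epsilon\Gamma=\Gamma$, taking $\epsilon=\alpha_*$ in the golden case. A commuting pair $((1,A_1),(\alpha,A_\alpha))$ generates an *action* $A=(A_\gamma)_{\gamma\in\Gamma}$, with
$$A_{\gamma+\delta}(x)=A_\delta(x+\gamma)A_\gamma(x).\tag{1.1}$$
We assume that the $A_\gamma$ are holomorphic on a strip $|\operatorname{Im}x|<h\le\infty$ and take values in ${\rm SL}(2,\mathbb R)$ for real $x$. A *conjugacy* replaces $A_\gamma(x)$ by $C(x+\gamma)^{-1}A_\gamma(x)C(x)$, where $C$ is holomorphic on the strip, real on $\mathbb R$, and $\det C=\pm1$. Define
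$$(RA)_\gamma(x)=A_{\epsilon\gamma}(\epsilon x).$$
In the golden case, $\mathfrak R$ is $R$ followed by a constant conjugacy.

Let $A:\mathbb R/\mathbb Z\to{\rm SL}(2,\mathbb R)$ be analytic and homotopic to a constant. We call $(\alpha,A)$ *simply critical* if the Lyapunov exponent $L$ of $(\alpha,A(\cdot+it))$ equals $2\pi|t|$ for small $t$. In Avila's terminology, it is critical with acceleration one. The self-dual AM map is simply critical for every $E\in\Sigma$ [13, Appendix A]. We identify $(\alpha,A)$ with the action generated by $A_1=\mathbf 1$ and $A_\alpha=A$.

**Theorem 1.3.** *For every quadratic irrational $\alpha\in(0,1)$ there is a real analytic surface $\mathcal M$, consisting of conjugacy classes of entire actions, on which $R$ is an analytic diffeomorphism. The set $K\subset\mathcal M$ where $L=0$ has the following properties.*

*(a) After a real translation of $x$, every simply critical map is conjugate near $\mathbb R$ to an action in $K$.*

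*(b) $K$ is compact and uniformly hyperbolic, with one stable and one unstable direction, and it contains its stable manifolds. The self-dual AM family is a curve in $\mathcal M$ that meets every stable manifold, always transversally.*

*(c) Two points of $K$ lie on the same stable manifold if and only if their rotation numbers $\rho$ agree up to sign modulo $\Gamma$. An orbit in $K$ converges to a periodic orbit if and only if $\rho\in\mathbb Q(\alpha)$. The period is the least $j\ge1$ with $\epsilon^j\rho\equiv\pm\rho\pmod\Gamma$.*

Corollary 5.1 adds the coupling constant as a second parameter. In the golden case, the eigenvalues conjectured in [15] can be computed as well.

**Theorem 1.4.** *Let $\alpha=\alpha_*$. At the fixed point $m_*$ of $R$ with $\rho=0$, the eigenvalues of $dR$ are the roots of $z^2-\phi^2z-\phi$. At the point $m_0$ of period 6 with $\rho=1/4$, the eigenvalues of $dR^6$ are the squares of the roots of $z^2-2\phi^4z-\phi^3$.*

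*Let $\mu=3.1342\ldots$ be the larger root of the first polynomial. The sets $\mu^n(\Sigma-E_*)$ converge, in the sense of Kuratowski, to a closed set that is invariant under multiplication by $\mu$. As $t\downarrow0$,*
$$L(E_*+t)=\bigl(c(\log t)+o(1)\bigr)\,t^{\log\phi/\log\mu},$$
*where $c$ is positive, continuous, and periodic with period $\log\mu$.*

The cubes of the first two roots are $30.790054\ldots$ and $-0.137579\ldots$. These are the numerical values $\mu_1$ and $\mu_5$ in [14].

The results have two limitations. The pair $P_*$ has all the properties stated in [14, Theorem 1.1], but we do not verify that it lies in the computer-generated enclosure of that paper. Also, the conjecture in [17] is formulated with constant scaling matrices and a linear change of parameters. For general $\rho$ we prove convergence only modulo $x$-dependent conjugacies, and Corollary 5.1 allows nonlinear changes of parameters. Constant scalings are obtained under the condition in Proposition 7.1.

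The idea that renormalization of the Harper equation stays within trigonometric polynomials of degree one is due to Buslaev and Fedotov [10]. Actions modulo conjugacy are used as in [11]. The area form in Section 3 is an analogue of Goldman's [6], and the trace formula in Section 6 is of Atiyah–Bott type [2,3]. To our knowledge, hyperbolicity results for critical cocycles have also been announced in lectures by Y. Pan, in joint work with Avila and Krikorian. We have not seen a written account.

The main point of our proof is that $R$ expands area by exactly $1/\epsilon$, while positivity forces one direction to expand strictly faster. For standard facts on hyperbolic sets we refer to [9].

## 2. A surface of commuting pairs

We write $\gamma=l+n\alpha$ for elements of $\Gamma$, and $z=e^{2\pi ix}$, $q=e^{2\pi i\alpha}$. A prime denotes Galois conjugation. Thus $\epsilon\epsilon'=\pm1$ and $n=(\gamma-\gamma')/(\alpha-\alpha')$. A scalar added to a matrix stands for a multiple of $\mathbf 1$.

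### 2.1. Frames

Let $\chi$ be the scalar action with $\chi_1=1$ and $\chi_\alpha=-z^{-1}$. A *frame* for $A$ is a holomorphic function $Z$ with values in ${\rm SL}(2,\mathbb C)$, defined for $h_0<\operatorname{Im}x<h$ with some $0\le h_0<h$, such that
$$A_\gamma(x)Z(x)=Z(x+\gamma)\operatorname{diag}\bigl(\chi_\gamma(x),\chi_\gamma(x)^{-1}\bigr).\tag{2.1}$$
An action has *degree zero* if its restriction to $\mathbb R$ lifts to the universal cover of ${\rm SL}(2,\mathbb R)$, with (1.1) preserved. When $A_1=\mathbf 1$, this means that $A_\alpha$ is homotopic to a constant. We call $A$ *admissible* if it has degree zero and has a frame.

Translation of $x$ by $\delta\in\Gamma$ is a conjugacy, with $C=A_\delta$. So the operations
$$(\iota A)_\gamma(x)=(-1)^lA_\gamma(x-\alpha/2),\qquad(\jmath A)_\gamma(x)=(-1)^nA_\gamma(x+1/2)$$
define commuting involutions on conjugacy classes. They commute with $R^j$ whenever $\epsilon^j$ acts trivially on $\Gamma/2\Gamma$. This holds for $j=6$, and for $j=3$ in the golden case.

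The operations $\iota$, $\jmath$, $R^{\pm1}$ preserve admissibility. Indeed, $\jmath\chi=\chi$, and $\iota\chi$ is conjugate to $\chi$ by means of $e^{\pi ix}$. Moreover, $\chi_\gamma(x)=(-1)^n\exp(-\pi in(2x+(n-1)\alpha))$ is conjugate, by means of $\exp\bigl(\pi i(x-x^2/(\alpha-\alpha'))\bigr)$, to
$$\chi^0_\gamma(x)=(-1)^{l+n+ln}\exp\frac{\pi i\gamma'(2x+\gamma)}{\alpha-\alpha'}.$$
The sign in front is $+1$ exactly when $\gamma\in2\Gamma$. Hence
$$R\chi^0=(\chi^0)^{\epsilon\epsilon'}.\tag{2.2}$$
If $\epsilon\epsilon'=-1$, the two columns of the frame have to be exchanged.

**Lemma 2.1.** *Let $A$ be admissible. Its frame is unique up to a constant diagonal factor. There is no invariant holomorphic line field on its strip. Every holomorphic matrix function $N$ on the strip with $N(x+\gamma)A_\gamma(x)=A_\gamma(x)N(x)$ is a constant scalar.*

**Proof.** A meromorphic 1-periodic function with $f(x+\alpha)=z^{\pm2}f(x)$ vanishes, as one sees by averaging $\log|f|$ over a horizontal period. This gives uniqueness of the frame, since $\Gamma$-periodic holomorphic functions are constant. It also shows that an invariant line field is spanned by a column of $Z$ where $Z$ is defined.

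Line bundles on an annulus are trivial. So such a field is spanned on the whole strip by a nonvanishing $v$ with $A_1(x)v(x)=v(x+1)$ and $A_\alpha(x)v(x)=g(x)v(x+\alpha)$, where $g$ has winding number $\pm1$. By minimality, the field is real either at all points of $\mathbb R$ or at none. In the first case $\bar v=\theta v$ on $\mathbb R$ with $\theta$ periodic. Then $g$ and $\bar g$ have the same winding number, which is impossible. In the second case, the basis $(\operatorname{Re}v,\operatorname{Im}v)$ shows that $A$ does not have degree zero.

Finally, the eigenvalues of $N$ are constant. If $N$ were not scalar, an eigenspace would define an invariant line field. ∎

In particular, a conjugacy between two admissible actions is unique up to sign.

### 2.2. Normal forms

Consider the smooth connected surface $\mathcal N=\{\nu=(k,p,w)\in\mathbb R^3:\ w^2+k^2p^2=1\}$. With $r=\sqrt{1+k^2}$, define an action $A^\nu$ by $A^\nu_1=\mathbf 1$ and
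$$A^\nu_\alpha(x)=r\bigl[p(r+D)+wJ\bigr]-\cos(2\pi x)\,(1+rD)+k\sin(2\pi x)\,S.\tag{2.3}$$
The determinant is 1. The point $(0,E/2,1)$ gives the self-dual AM map with $\xi=0$. By connectedness, every $A^\nu$ has degree zero. Conjugation by $D$ sends $\nu$ to $\nu^-=(-k,p,-w)\ne\nu$.

**Lemma 2.2.** *Let $A$ be an action of degree zero with $A_1=\mathbf 1$. Assume that $A_\alpha$ is a trigonometric polynomial of degree one whose trace is a constant minus $2\cos2\pi x$. Then $A$ has a frame that is holomorphic at $z=0$, and a constant matrix conjugates $A$ to some $A^\nu$. These data can be chosen locally analytic in parameters. The only entire conjugacies among the actions $A^\nu$ are $\pm\mathbf 1$ and $\pm D$.*

**Proof.** At $z=0$, the matrix $-zA_\alpha$ is a projection of rank one. On a small disk, the graph transform therefore gives two transversal invariant line fields, holomorphic in $z$ and in parameters. The expanding multiplier is $-z^{-1}e^{u(z)}$ with $u(0)=0$. Since $\alpha$ is Diophantine, we can solve $u(z)=v(qz)-v(z)$. This yields the frame.

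Write $A_\alpha=a_0+a_c\cos2\pi x+a_s\sin2\pi x$. The determinant is a quadratic form of signature $(2,2)$. The identity $\det A_\alpha=1$ says that $a_0,a_c,a_s$ are orthogonal for this form, and that $\det a_c=\det a_s=d$ and $\det a_0=1-d$ for some $d$.

Suppose $d>0$. We may take $a_s=\sqrt d\,J$. Then $a_c$ is symmetric with trace $-2$, so $d\le1$. Also $a_0$ lies in a negative definite plane, so $d\ge1$. Equality forces $a_c=-\mathbf 1$ and $a_0=0$, contrary to degree zero.

Thus $d=-k^2$, and we may take $a_c=-(1+rD)$. Now $a_s$ is off-diagonal, and the diagonal part of $a_0$ is a multiple of $r+D$. If $k\neq0$, a diagonal conjugacy makes $a_s=kS$, and orthogonality gives (2.3). If $k=0$, the off-diagonal entries of $a_0$ have negative product, and this persists nearby. We make them opposite, and orthogonality again gives (2.3). Both normalizations are analytic in parameters.

By uniqueness of frames, an entire conjugacy between two normal forms is holomorphic at $z=0$. By reality it is holomorphic at $\infty$, so it is constant. It preserves $a_c$ and is thus diagonal. Comparing off-diagonal entries finishes the proof. ∎

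To an admissible action we associate a vector bundle $\mathcal V(A)$ on the $z$-sphere. Over the annulus $|\operatorname{Im}x|<h$ it is the quotient of the trivial bundle by $(1,A_1)$. We attach trivial bundles over disks about $0$ and $\infty$, using $Z(x)$ and $\overline{Z(\bar x)}$. This bundle has trivial determinant and a real structure. By (2.1), the map $(\alpha,A_\alpha)$ extends to it, with simple poles at $0$ and $\infty$. Lemma 2.2 shows that $\mathcal V(A^\nu)$ is trivial.

**Lemma 2.3.** *If $A$ is admissible, then $\mathcal V(A)$ or $\mathcal V(\iota A)$ is trivial. If $\mathcal V(A)$ is trivial, then $A$ is conjugate on its strip to some $A^\nu$. In an analytic family of actions with frames, this condition is open, and $\nu$ and the conjugacy can be chosen locally analytic.*

**Proof.** We use the Birkhoff–Grothendieck theorem [8, Chapter 8]: $\mathcal V(A)\cong\mathcal O(d)\oplus\mathcal O(-d)$ with $d\ge0$, the case $d=0$ is open, and the trivialization normalized at one point depends analytically on parameters.

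If $d=0$, use the basis of sections that equals $\mathbf 1$ at $x=0$. It is real. In this basis $A_1=\mathbf 1$, and $A_\alpha$ is a Laurent polynomial of degree one whose trace has residue $-1$ at $z=0$. So Lemma 2.2 applies.

If $d>0$, some nonzero section vanishes at $z=0$. Multiply it by $e^{-\pi ix}$ and take the real or imaginary part. This gives a real antiperiodic section $f_0\ne0$ over the $x$-plane, of size $O(e^{-\pi|\operatorname{Im}x|})$ in the frames. Let $f_j$ be its image under $(\alpha,A_\alpha)^j$. The function $\det(f_0,f_1)$ is periodic and bounded, hence constant. It is nonzero by Lemma 2.1, and we scale it to $\pm1$.

It follows that $f_1+f_{-1}=vf_0$, with $v$ real, periodic and entire. The first component of $f_0$ in the frame is asymptotic to $cz^{1/2}$, where $c\ne0$ because $\det(f_0,f_1)\neq0$. Hence $v(x+\alpha)\sim-e^{-\pi i\alpha}z^{-1}$ as $z\to0$. This means that $v(x+\alpha)=E-2\cos2\pi(x+\alpha/2)$ for some $E$. In the basis $(f_0,-f_{-1})$ we have
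$$A_1=-\mathbf 1,\qquad A_\alpha(x)=\begin{bmatrix}v(x+\alpha)&-1\\1&0\end{bmatrix}.$$
So the extension of $\iota A$ to the plane is conjugate to an AM action, and $\mathcal V(\iota A)$ is trivial. ∎

### 2.3. The surface

Let $\mathcal M$ be the set of entire admissible actions modulo conjugacy, and let $[\nu]$ be the class of $A^\nu$. By the last two lemmas, $\mathcal M$ is covered by two copies $[\mathcal N]$ and $\iota[\mathcal N]$ of the surface $\mathcal N/(\nu\sim\nu^-)$. We now determine how they overlap.

For $k\ne0$ put $|k|p=\cos\beta$, $w=\sin\beta$, $\varsigma=-\operatorname{sgn}k$, and $M=(r+D)/|k|$. Multiplying out shows that
$$B(x):=M^{1/2}A^\nu_\alpha(x)M^{-1/2}=Me^{(\beta/2+\varsigma\pi x)J}(r-|k|D)e^{(\beta/2-\varsigma\pi x)J}.$$
This factorization was suggested by the unitary AM operator [19]. The action $\iota A^\nu$ is conjugate to the one generated by $\mathbf 1$ and
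$$e^{-\varsigma\pi(x+\alpha)J}B(x-\alpha/2)e^{\varsigma\pi xJ}.\tag{2.4}$$
The term $r/|k|$ of $M$ contributes to (2.4) a constant matrix of determinant $1+k^{-2}$. The term $D/|k|$ contributes a first harmonic with trace $-2\cos2\pi x$. By Lemma 2.2, $\iota A^\nu$ is conjugate, with determinant $+1$, to a unique $A^{\hat\iota\nu}$. The map $\hat\iota$ is an analytic involution of $\{k\ne0\}$ that replaces $|k|$ by $1/|k|$.

If $k=0$, then $\iota[\nu]\notin[\mathcal N]$, since otherwise Lemma 2.3 would keep $\hat\iota$ bounded near $\nu$. So the two copies are glued exactly along $k\neq0$. The function $|k|$ extends continuously to $\mathcal M$ with values in $[0,\infty]$, and it separates points that have no common chart. Thus $\mathcal M$ is a Hausdorff analytic surface. By Lemma 2.3, both $R$ and $R^{-1}$ are analytic on $\mathcal M$.

### 2.4. The critical set

For an admissible action define
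$$L=\lim\frac1{|n|}\log\max_{0\le x\le1}\|A_\gamma(x)\|,\qquad \rho=\lim\frac{\theta_\gamma}{2\pi n},$$
where $|n|\to\infty$ with $\gamma=l+n\alpha$ bounded. Here $\theta_\gamma$ is the angle by which the lift of $A_\gamma(0)$ turns a fixed vector. For $A_1=\mathbf 1$ these are the usual Lyapunov exponent and fibered rotation number. So the limits exist by Lemma 2.3.

A change of lifts adds an element of $\Gamma$ to $\rho$. A conjugacy $C$ preserves $L$ and multiplies $\rho$ by $\det C$. The formula for $n$ in terms of $\gamma'$, and the definitions of $\iota$ and $\jmath$, give
$$L(RA)=L(A)/\epsilon,\qquad \rho(RA)\equiv\epsilon'\rho(A),\qquad\rho(\iota A)\equiv\rho(A)+\tfrac\alpha2,\qquad \rho(\jmath A)\equiv\rho(A)+\tfrac12,\tag{2.5}$$
with congruences modulo $\Gamma$. Uniform hyperbolicity of an action means that $\min_{0\le x\le1}\|A_\gamma(x)\|$ grows exponentially in $|n|$. This is an open property, preserved by conjugacies, $\iota$ and $R^{\pm1}$.

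Let $\tilde K\subset\mathcal N$ and $K\subset\mathcal M$ be the sets of actions that are not uniformly hyperbolic. As $|p|\to\infty$ we have $A^\nu_\alpha=p(1+D)+O(1)$, because $|kp|\le1$. The cone criterion shows that $p$ is bounded on $\tilde K$. So the family
$$\mathcal K=\{A^\nu,\ \iota A^\nu:\ \nu\in\tilde K,\ |k|\le1\}$$
is compact. It represents every point of $K$, so $K$ is compact and invariant.

Since $L$ is locally bounded, (2.5) implies that $L=0$ on every forward orbit with compact closure. Off $K$ we have $L>0$. Thus $K=\{L=0\}$, and $K$ contains every point whose forward orbit has compact closure.

## 3. An area form

Given an action $A$, let $\Gamma$ act on ${\rm sl}(2,\mathbb C)$-valued functions by $(\gamma f)(x)=A_\gamma(x)^{-1}f(x+\gamma)A_\gamma(x)$, and on scalar functions by translation. A tangent vector to $\mathcal M$ at $[A]$ defines a 1-cocycle $\xi_\gamma=A_\gamma^{-1}\dot A_\gamma$, that is, $\xi_{\gamma+\delta}=\xi_\gamma+\gamma\xi_\delta$. It is determined up to an entire coboundary $(df)_\gamma=\gamma f-f$. On an upper half-plane we have $\xi=df$ with $f=\dot ZZ^{-1}$.

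For a scalar 1-cocycle $c$, the expression $\int_x^{x+\gamma}c_\delta-\int_x^{x+\delta}c_\gamma$ is independent of $x$, is bilinear and alternating in $(\gamma,\delta)$, and vanishes on coboundaries. Denote its value for $(\gamma,\delta)=(1,\alpha)$ by $\mathcal I(c)$. Multiplication by $\epsilon$ has determinant $\epsilon\epsilon'$ on $\Gamma$, so
$$\mathcal I(Rc)=\epsilon'\,\mathcal I(c),\qquad (Rc)_\gamma(x)=c_{\epsilon\gamma}(\epsilon x).\tag{3.1}$$

Let $\xi,\eta$ be tangent cocycles, with $\xi=df$ on an upper half-plane. The operator $g\mapsto g(\cdot+1)-g$ is surjective on entire functions, so their second cohomology over $\Gamma$ vanishes. Hence the 2-cocycle $\operatorname{tr}(\xi_\gamma\cdot\gamma\eta_\delta)$ equals $db$ for a real entire 1-cochain $b$. It is also the coboundary of $\operatorname{tr}(f\eta)$. Define
$$\omega(\xi,\eta)=\operatorname{Im}\mathcal I\bigl(\operatorname{tr}(f\eta)-b\bigr).$$

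Another choice of $b$ changes $\mathcal I$ by a real number. Another choice of $f$ adds an invariant function. This contributes a coboundary, because $\eta$ is a coboundary on the half-plane. If $\xi=dg$ or $\eta=dg$ with $g$ real and entire, we can take $b=\operatorname{tr}(g\eta)$ or $b_\gamma=-\operatorname{tr}(\xi_\gamma\cdot\gamma g)$, respectively, and we get $\omega=0$. So $\omega$ is a well-defined bilinear form on $T\mathcal M$. It is preserved by $\iota$ and $\jmath$.

Consider the nonvanishing vector field $X=w\,\partial_p-k^2p\,\partial_w$ on $\mathcal N$. It spans the kernel of $dk$.

**Proposition 3.1.** *The form $\omega$ is an area form, and $R^*\omega=\epsilon'\omega$. On $\mathcal N$ we have $\omega(\cdot,X)=-dk$.*

**Proof.** The scaling law follows from (3.1). On $\mathcal N$ we have $\xi_1=\eta_1=0$. The cocycles then factor through the cyclic group $\Gamma/\mathbb Z$, and we can take $b_1=b_\alpha=0$. So
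$$\omega(\xi,\eta)=\operatorname{Im}\int_x^{x+1}\operatorname{tr}(f\eta_\alpha).\tag{3.2}$$
For $\eta=\xi$ the integral equals $-\frac12\int_0^1\operatorname{tr}\xi_\alpha^2$, which is real. Thus $\omega$ is alternating.

Now let $\eta_\alpha=A_\alpha^{-1}N$, where $N=XA_\alpha=r[w(r+D)-k^2pJ]$. Dots denote derivatives along $\xi$. Put $k=\sinh a$ and $U=e^{-iaJ/2}$. Then
$$U^{-1}A_\alpha U=\begin{bmatrix}-z^{-1}+2r^2p&u\\-\bar u&0\end{bmatrix}+O(z),\qquad u=r(ikp-w),$$
with $|u|=r$ and $Xu=-iku$. We can take $Z=U(\mathbf 1+zY+O(z^2))$, and (2.1) gives $Y_{12}=u$. Hence $f=-\frac i2\dot aJ+zU\dot YU^{-1}+O(z^2)$.

The integral in (3.2) is the constant term of $\operatorname{tr}(fA_\alpha^{-1}N)$. The constant term of $A_\alpha^{-1}N$ has $J$-component $-r^3$, and the residue of $U^{-1}A_\alpha^{-1}U$ is $\operatorname{diag}(0,-1)$. So the integral equals $-ir^3\dot a+ik\bar u\dot u$. Its imaginary part is $-r^2\dot k+k^2\dot k=-\dot k$. Since $dk$ vanishes nowhere on $\mathcal N$, the form is nondegenerate. ∎

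## 4. Hyperbolicity

### 4.1. Invariant matrix measures

A *state* of $A$ is a nonzero Radon measure $Q$ on $\mathbb R$, with values in the positive semidefinite real symmetric matrices, such that
$$dQ(x+\gamma)=A_\gamma(x)\,dQ(x)\,A_\gamma(x)^{\top},\qquad\gamma\in\Gamma .$$
A state has full support. Put $|Q|=\operatorname{tr}Q([0,1))$.

Every $A\in\mathcal K$ has a state. Indeed, since $A$ is not uniformly hyperbolic, it has a bounded nonzero orbit $(x_0+n\alpha,y_n)_{n\in\mathbb Z}$. Put the mass $e^{-t|n|}y_ny_n^\top$ at $x_0+n\alpha$ modulo 1, normalize, and take a weak limit as $t\downarrow0$. The set of pairs $(A,Q)$ with $A\in\mathcal K$ and $|Q|=1$ is compact.

Fix $h$ so large that $\epsilon h+1/\epsilon<h-1$, and that all actions in $\mathcal K$ have frames on $\operatorname{Im}x>h-1$. Denote by $\|\cdot\|_t$ the supremum norm on the disk $|x|<t$.

**Lemma 4.1.** *For every $\delta>0$ there is a constant $C_\delta$ such that*
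$$\|f\|_{h-1}^2\le\delta\|f\|_h^2+\frac{C_\delta}{|Q|}\int_{(-1,1)}\operatorname{tr}(f\,dQ\,f^\top)$$
*for all states $Q$ of actions in $\mathcal K$, and all matrix functions $f$ that are holomorphic on $|x|<h$ and real for real $x$.*

**Proof.** Otherwise, compactness and Montel's theorem yield a pair $(A,Q)$ and a function $f\ne0$ for which the integral vanishes. Let $u$ be a nonzero row of $f$. For $|\gamma|<1/2$, both $u(x)$ and $u(x+\gamma)A_\gamma(x)$ annihilate $dQ(x)$ on $(-\frac12,\frac12)$. So they are parallel on a dense subset of this interval, and hence identically. The line field $\ker u$ then extends, by the action, to an invariant line field on $|\operatorname{Im}x|<h$. This contradicts Lemma 2.1. ∎

### 4.2. Decay of mass

A *chain* is a sequence of actions $A^{(n)}\in\mathcal K$, together with conjugacies $\Psi_n$ from $RA^{(n)}$ to $A^{(n+1)}$. By Lemmas 2.1 and 2.3, the possible triples $(A^{(n)},A^{(n+1)},\Psi_n)$ form a compact set, for locally uniform convergence.

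Write $A=A^{(0)}$. The functions defined by $C_0=\mathbf 1$ and $C_{n+1}(x)=C_n(\epsilon x)\Psi_n(x)$ conjugate $R^nA$ to $A^{(n)}$. A state $Q$ of $A$ determines states $Q_n$ of $A^{(n)}$ by
$$dQ(\gamma+\epsilon^nx)=B_{n,\gamma}(x)\,dQ_n(x)\,B_{n,\gamma}(x)^\top,\qquad B_{n,\gamma}(x)=A_\gamma(\epsilon^nx)C_n(x).\tag{4.1}$$
The left hand side is the pullback of a measure, and $Q_n$ does not depend on $\gamma$.

**Lemma 4.2.** *There are $c>0$ and $\vartheta>1/\epsilon$ such that $a_n:=|Q|/|Q_n|\ge c\vartheta^n$ for all chains and states.*

**Proof.** All constants below are uniform. By compactness, $a_n\le Ca_{n+1}$.

Let $\Gamma_n$ be the set of numbers $\sum_{j<n}d_j\epsilon^j$ with integer digits $0\le d_j\le1/\epsilon$. These sets lie in a fixed interval and are $\epsilon^{n-1}$-dense in $[0,1]$. They are $c\epsilon^n$-separated, since a nonzero difference is an algebraic integer whose conjugate is $O(\epsilon^{-n})$. Thus $\#\Gamma_n\asymp\epsilon^{-n}$.

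Put $b_n=\sum_{\gamma\in\Gamma_n}\|B_{n,\gamma}\|_h^2$. For integers $d$ we have $A^{(n)}_d=\pm\mathbf 1$, and therefore
$$B_{n+1,\gamma+d\epsilon^n}(x)=\pm B_{n,\gamma}(\epsilon x+d)\Psi_n(x).$$
Apply Lemma 4.1 with the state $Q_n$. By (4.1) and the separation of $\Gamma_n$, the integrals add up to at most $C|Q|$. So
$$b_{n+1}\le C\sum_{\gamma\in\Gamma_n}\|B_{n,\gamma}\|^2_{h-1}\le C\delta\, b_n+CC_\delta\, a_n .$$
Dividing by $a_{n+1}$ and taking $\delta$ small shows that $b_n/a_n$ is bounded. Since $\det B_{n,\gamma}=\pm1$, we obtain
$$c\,\epsilon^{-n}\le\#\Gamma_n\le b_n\le Ca_n .\tag{4.2}$$

The ratios $a_n$ are multiplicative along a chain. So it suffices to find $N$ such that $\epsilon^Na_N\ge2$ for all chains and states. Suppose there is no such $N$. If $\epsilon^Na_N<2$, then (4.2), applied from time $n$ to time $N$, gives $\epsilon^na_n\le C$ for all $n\le N$. Passing to a limit, we find a chain and a state with $\epsilon^na_n\asymp1$ for all $n$.

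By (4.2), we then have $\|B_{n,\gamma}\|_h\le C$ for at least half of the $\gamma\in\Gamma_n$. The corresponding intervals $[\gamma,\gamma+\epsilon^n]$ cover a set whose Lebesgue measure is bounded below. So a set of positive measure is covered for infinitely many $n$. By Lebesgue's differentiation theorem, it contains a point $x_0$ with the following property: for some constant matrix $q_0$, the total variation of $dQ-q_0\,dx$ on $(x_0-t,x_0+t)$ is $o(t)$.

Choose intervals as above that contain $x_0$, with left endpoints $\gamma_n$. Along a subsequence, $A^{(n)}\to A^{(\infty)}$ and $B_{n,\gamma_n}\to B$, while $\epsilon^{-n}Q_n$ converges to a state $Q_\infty$ of $A^{(\infty)}$. By (4.1), this state has the density $B^{-1}q_0B^{-\top}$ on $(-h,h)$.

It follows that $B^{-1}q_0B^{-\top}J$ is nonzero, traceless, holomorphic on $|x|<h$, and invariant under $A^{(\infty)}$. It extends by the action to the strip $|\operatorname{Im}x|<h$. This contradicts Lemma 2.1. ∎

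### 4.3. Expansion and contraction

**Proposition 4.3.** *The set $K$ is uniformly hyperbolic, with one-dimensional stable and unstable directions. On $\tilde K$, the field $X$ is transversal to the stable direction.*

**Proof.** If $Q$ is a state and $\xi$ is a tangent cocycle, then $\operatorname{tr}(J\xi_\gamma\,dQ)$ is a cocycle of scalar measures. Let $\langle Q,\xi\rangle$ be its image under $\mathcal I$, computed with half-open intervals. This depends only on the tangent vector. Measures are rescaled without a Jacobian, so the argument for (3.1) gives
$$|\langle Q,\xi\rangle|=|\langle Q_n,dR^n\xi\rangle|\le C|Q_n|\,\|dR^n\xi\|.\tag{4.3}$$

Take $\xi=X$. The symmetric matrix $J\xi_\alpha(x)$ has determinant $\det(XA_\alpha)=r^2k^2$. For $k\ne0$ it is definite for all real $x$, so $\langle Q,X\rangle\neq0$. For $k=0$ it equals $\operatorname{diag}(2,0)$, and $dQ_{22}(x+\alpha)=dQ_{11}(x)$. In this case $\langle Q,X\rangle=|Q|$.

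By compactness, $|\langle Q,X\rangle|\ge c|Q|$ for $|k|\le1$. The same holds for the image of $X$ under $\iota$. Lemma 4.2 and (4.3) now give $\|dR^n\|\ge c\vartheta^n$ on $K$. On the other hand, $|\det dR^n|\asymp\epsilon^{-n}$ by Proposition 3.1. So the smaller singular value of $dR^n$ is at most $C(\epsilon\vartheta)^{-n}$.

A uniform exponential gap between the singular values implies a dominated splitting [12]. By the two bounds just obtained, this splitting is hyperbolic. Finally, (4.3) shows that $\|dR^nX\|\to\infty$ at every point of $\tilde K$. ∎

## 5. Proof of Theorem 1.3

We start with (a). Let $(\alpha,A)$ be simply critical. An analytic cocycle is uniformly hyperbolic where its Lyapunov exponent is positive and locally affine in $\operatorname{Im}x$, and its invariant line fields are then holomorphic [13, Theorem 6]. So on some strip $0<\operatorname{Im}x<h$, a periodic holomorphic change of basis brings $A$ to the form $\operatorname{diag}(g,g^{-1})$, where $\log|g|$ has mean $2\pi\operatorname{Im}x$.

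Hence $g=-e^{-2\pi i(x-x_0)}e^{u(x)}$, with $x_0$ real and $u$ periodic of mean zero. Solving $u(x)=v(x+\alpha)-v(x)$ and translating by $x_0$ produces a frame. Lemma 2.3 and $L=0$ give (a).

Next we use the following facts about Schrödinger operators [4,5,7]. The map with energy $E$ is uniformly hyperbolic exactly when $E\notin\Sigma$. Its rotation number decreases continuously from $1/2$ to $0$. It is locally constant exactly off $\Sigma$, and there it belongs to $\frac12\Gamma$.

The stable manifolds lie in $K$, by Section 2.4. We claim that $\rho$ is constant along them. Along a path in $\mathcal M$, continuous local choices of representatives and lifts determine a continuous real branch of $\rho$, unique up to sign and an additive constant. By (2.5), its oscillation is multiplied by $1/\epsilon$ under $R$. The images of a compact piece of a stable manifold lie in $K$, and their diameters tend to zero. So the oscillation on this piece is zero.

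Lift the stable manifolds to $\mathcal N$. By Proposition 4.3 they are locally graphs over the $k$-axis, of uniform size on compact sets. Since $\tilde K\cap\{|k|\le C\}$ is compact, they continue to graphs over the whole axis. We call these graphs *arcs*. Each arc contains exactly one point $(0,E/2,\pm1)$, and $E\in\Sigma$. Every stable manifold meets $[\mathcal N]$, because it is transversal to the curve $\iota[\{k=0\}]$. This completes the proof of (b).

On $\mathcal N$, taking the identity as the lift of $A_1$ makes $\rho$ a function with values in $\mathbb R/\mathbb Z$. It satisfies $\rho(\nu^-)=-\rho(\nu)$. From (2.4),
$$\rho(\hat\iota\nu)=\rho(\nu)+\operatorname{sgn}(k)\,\alpha/2 .$$
Since $\hat\iota$ is an involution, it must reverse the sign of $k$.

Let $\mathcal A(t)$ be the set of arcs with $\rho=t$. The map $\iota$ commutes with $R^6$, so it permutes the stable manifolds. Thus $\hat\iota$ maps the half $\pm k>0$ of an arc in $\mathcal A(t)$ onto the half $\mp k>0$ of an arc in $\mathcal A(t\pm\alpha/2)$. This defines bijections $\mathcal A(t)\to\mathcal A(t\pm\alpha/2)$.

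We claim that all arcs in $\mathcal A(t)$ project into a single stable manifold $W(t)$. If $2t\notin\Gamma$, there is only one arc. If $t=0$ or $t=1/2$, there are two, and they are exchanged by $\nu\mapsto\nu^-$. The bijections carry the claim from $t$ to $t\pm\alpha/2$, with
$$W(t+\alpha/2)=\iota W(t)=W(t-\alpha/2).$$
So the claim holds for all $t$, and $W(t+\alpha)=W(t)=W(-t)$. This proves the first statement in (c).

By (2.5), a stable manifold is therefore invariant under $R^j$ if and only if $\epsilon^j\rho\equiv\pm\rho$. In that case the $R^j$-orbit of any of its points is a Cauchy sequence, and it converges exponentially to the unique fixed point on this manifold. Such a $j$ exists if and only if $\rho\in\mathbb Q(\alpha)$, since $\epsilon$ permutes each finite group $N^{-1}\Gamma/\Gamma$. ∎

**Remark.** The same bijections show that $\mathcal A(t)$ has two elements whenever $2t\in\Gamma$. Thus all allowed gaps of $\Sigma$ are open. This is a special case of a recent theorem of Borgnia and Faust [20], which we have not used.

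**Corollary 5.1.** *Let $m\in K$ have period $j$. Near $m$, the surface $\mathcal M$ is the slice $s=0$ of a three-dimensional manifold of conjugacy classes, on which $R^j$ is a local analytic diffeomorphism that multiplies $s$ by $\epsilon^{-j}$. The point $m$ is hyperbolic, with two unstable directions.*

*Every analytic family of maps through a simply critical map attracted by $m$ is carried into this manifold by translations and an iterate of $R^j$. For a two-parameter family transversal to the stable manifold, the further iterates converge, after reparametrization, to the local unstable manifold of $m$. The AM family with parameters $(E,\log\lambda)$ is transversal.*

**Proof.** Replace $\chi(x)$ by $\chi(x+is/2\pi)$, and put $\lambda=e^s$ and $\tilde r=\sqrt{\lambda^2+k^2}$. In (2.3), replace $r+D$ by $\tilde r+\lambda D$, and $1+rD$ by $\lambda+\tilde rD$. Near $s=0$, Lemma 2.2 and the part of Lemma 2.3 on trivial bundles hold with the same proofs. The case $\det a_c>0$ requires $\det a_c\ge1$ and is now excluded by continuity. By (2.2), $R$ replaces $s$ by $s/\epsilon$.

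Under a perturbation of a simply critical map, uniform hyperbolicity persists on a substrip of $0<\operatorname{Im}x<h$. So the construction in (a) applies with a complex $x_0$, whose imaginary part determines $s$. Convergence follows from the inclination lemma. For the AM family we have $s=\log\lambda$, so transversality follows from (b). ∎

## 6. Eigenvalues and scaling factors

From now on $\alpha=\epsilon=\alpha_*$, so that $\alpha'=-\phi$.

### 6.1. Commuting perturbations

Let $\mathcal E$ be the $\Gamma$-module of entire ${\rm sl}(2,\mathbb C)$-valued functions associated with an action in $\mathcal M$. Write $H^i=H^i(\Gamma,\mathcal E)$. On the half-planes where the frame and its mirror image are defined, the invariant functions are the multiples of $\Pi_+=ZDZ^{-1}$ and of its mirror image $\Pi_-$. Define functionals on $H^1$ by $\ell_\pm(\xi)=\mathcal I(\operatorname{tr}(\Pi_\pm\xi))$.

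**Lemma 6.1.** *We have $H^0=H^2=0$. The map $(\ell_+,\ell_-):H^1\to\mathbb C^2$ is onto, and its kernel is the complexified tangent space of $\mathcal M$.*

**Proof.** We may assume $A=A^\nu$, since $\iota$ only translates the module. Lemma 2.1 gives $H^0=0$. Surjectivity of $f\mapsto f(\cdot+1)-f$ gives $H^2=0$. It also shows that every class has a representative with $\xi_1=0$. Here $\xi_\alpha$ can be any periodic entire function, and $\ell_\pm(\xi)$ is the constant Laurent coefficient of $\operatorname{tr}(\Pi_\pm\xi_\alpha)$.

The functions $\Pi_\pm$ are power series in $z^{\pm1}$. If $\ell_+$ and $\ell_-$ were dependent, then $\Pi_+$ would be constant, contrary to $H^0=0$. The tangent space lies in their common kernel, and it injects into $H^1$ by Proposition 3.1. It remains to show that this kernel has dimension at most 2.

Let $\ell_\pm(\xi)=0$. Then $\xi=df_\pm$ on two half-planes, with $f_\pm$ periodic. To see this in the frames, solve for the diagonal entry by Fourier series and for the other entries by geometric series. Subtract from $\xi$ the coboundary of the sum of the principal parts of $f_+$ at $0$ and of $f_-$ at $\infty$. Then $f_+$ is holomorphic at $0$, and $f_-$ at $\infty$. Consequently
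$$A_\alpha\xi_\alpha=f_\pm(qz)A_\alpha-A_\alpha f_\pm(z)=\dot a_-z^{-1}+\dot a_0+\dot a_+z,\qquad\operatorname{tr}\dot a_\pm=0 .$$
This polynomial is orthogonal to $A_\alpha=a_-z^{-1}+a_0+a_+z$ with respect to the form $\det$.

In this orthogonality relation, the coefficients of $z^{\pm2}$ leave two dimensions for each of $\dot a_\pm$. The other coefficients prescribe the pairings of $\dot a_0$ with $a_-,a_0,a_+$. For $k\ne0$ these three matrices are independent, so the total dimension is 5. For $k=0$ we have $a_+=a_-$. This frees one more dimension for $\dot a_0$, but it requires $\dot a_+-\dot a_-\perp a_0$. Since $\mathbf 1,a_+,a_0$ are independent, the total is again 5. The coboundaries of constant matrices account for three of these dimensions. ∎

### 6.2. A trace formula

Define also $(\mathsf sA)_\gamma(x)=A_{-\gamma}(\alpha-x)$. From (2.3) we get $\mathsf sA^\nu=SA^\nu S$. Since $\mathsf s$ commutes with $\iota$ on classes, it acts trivially on $\mathcal M$.

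Suppose that $[A]$ is fixed by a composition $g$ of the operations $R,\iota,\jmath,\mathsf s$. Then there is a conjugacy $\Psi$, unique up to sign, with
$$A_{\kappa\gamma}(\kappa x+c)\Psi(x)=\pm\Psi(x+\gamma)A_\gamma(x).$$
Here $\kappa=\pm\alpha^j$, $c\in\frac12\Gamma$, and the sign depends on $\gamma$.

We call $x\in\mathbb R/\Gamma$ a fixed point of $g$ if $\kappa x+c+\gamma=x$ for some $\gamma\in\Gamma$. Its *return matrix* is $M=A_\gamma(\kappa x+c)\Psi(x)$. Up to sign and similarity, $M$ depends only on $x$ modulo $\Gamma$. Put
$$y(M)=1-\operatorname{tr}\operatorname{Ad}M=2-(\operatorname{tr}M)^2/\det M,$$
and denote the value at $x$ by $y_x(g)$. We have $y(M^2)=2-y(M)^2$ and $y(M^3)=y(M)^3-3y(M)$. Since $M$ is real, $y>2$ implies $\det M=-1$, which in turn implies $y\ge2$.

Consider a second composition that fixes $[A]$ and commutes with $g$ up to a translation in $\Gamma$. It permutes the fixed points of $g$. By uniqueness of conjugacies, it preserves the numbers $y_x(g)$.

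**Proposition 6.2.** *Let $|\kappa|<1$, and let $\tau(g)$ be the trace of $dg$ at $[A]\in\mathcal M$. Then*
$$\tau(g)+\frac{1+\operatorname{sgn}\kappa}\kappa=\frac{\operatorname{sgn}(1-\kappa')}{1-\kappa}\sum_x\bigl(y_x(g)-1\bigr),\tag{6.1}$$
*where the sum is over the fixed points of $g$ in $\mathbb R/\Gamma$.*

**Proof.** Put $(Tf)(x)=\Psi(x)^{-1}f(\kappa x+c)\Psi(x)$ and $(T\xi)_\gamma=T\xi_{\kappa\gamma}$. On the tangent space, $T$ acts as $dg$. If $\kappa>0$, then $T\Pi_\pm=\kappa\kappa'\Pi_\pm$ by (2.2), and so $\ell_\pm\circ T=\kappa^{-1}\ell_\pm$ by (3.1). If $\kappa<0$, then $T$ exchanges the lines spanned by $\ell_+$ and $\ell_-$. By Lemma 6.1, the left hand side of (6.1) is the trace of $T$ on $H^1$.

The cohomology is computed by the Koszul complex $\mathcal E\to\mathcal E^2\to\mathcal E$. Lift the automorphism $\kappa$ of $\Gamma$ to the Koszul resolution. This gives a chain map that induces $T$. Its entries are finite integer combinations of operators $T\gamma$, with coefficients that do not depend on the module.

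Each $T\gamma$ is a weighted composition with the contraction $x\mapsto\kappa x+c+\gamma$. On the Hardy space of a large disk it is of trace class, with trace $(1-y_x(g))/(1-\kappa)$, where $x$ is the fixed point of the contraction [3]. These points, taken modulo $\Gamma$, correspond bijectively to the classes of $\gamma$ in $\Gamma/(1-\kappa)\Gamma$. So the alternating sum of the traces of the chain map is
$$\sum_{[\gamma]}n_{[\gamma]}\frac{1-y_x(g)}{1-\kappa},\tag{6.2}$$
with integers $n_{[\gamma]}$ that do not depend on the module.

To find these integers, replace $\mathcal E$ by the one-dimensional module given by a character $\psi$ of $\Gamma/(1-\kappa)\Gamma$, and $T$ by 1. The alternating trace is then $\sum n_{[\gamma]}\psi(\gamma)$. For $\psi\ne1$ it is zero, since the cohomology vanishes. For $\psi=1$ it is $(1-\kappa)(1-\kappa')$, whose modulus is the order of the group. Hence $n_{[\gamma]}=\operatorname{sgn}(1-\kappa')$.

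It remains to see that (6.2) equals $-\operatorname{tr}(T|H^1)$. Let $T_i$ be a component of the chain map, and let $t\ne0$. If $f$ is in the Hardy space and $(T_i-t)f$ is entire, then $f$ is entire, because the equation enlarges its domain repeatedly. So the Riesz decomposition for $t$ restricts to entire functions.

The Koszul complex thus splits into a finite-dimensional complex of generalized eigenvectors and a complex on which $T-t$ is bijective. Therefore the alternating sum of the multiplicities of $t$ is the same on the Hardy spaces and on cohomology. Multiplying by $t$ and summing, Lidskii's theorem gives the assertion. ∎

### 6.3. The top of the spectrum

Apply (6.1) at $m_*$ to $R$, $R^2$ and $R^3$. For the first two, the only fixed point is $x=0$. For $R^3$ there are also the three nonzero points of $\frac12\Gamma/\Gamma$. They are permuted cyclically by $R$, so they share one value $\hat y$. Put $y=y_0(R)$ and $\tau=\tau(R)$. Since $\det dR=-\phi$, we obtain
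$$\begin{aligned}\tau+2\phi&=\phi^2(y-1),\\ \tau^2+2\phi+2\phi^2&=\phi(y^2-1),\\ \tau^3+3\phi\tau+2\phi^3&=\tfrac12\phi^2\bigl(y^3-3y+3\hat y-4\bigr).\end{aligned}$$
The first two equations give $(y-2\phi)(y-\phi^2)=0$. In both cases $y>2$, so $\det\Psi=-1$, and hence $\hat y\ge2$. If $y=\phi^2$, then $\tau=1$ and $\hat y=\phi<2$, which is impossible. Therefore
$$\tau=\phi^2,\qquad y=\hat y=2\phi .\tag{6.3}$$

This proves the first statement of Theorem 1.4. It also shows that the return matrix of $R^3$ at $x=\alpha/2$ has, up to a common sign, the eigenvalues $\zeta^{1/2}$ and $-\zeta^{-1/2}$, where
$$\zeta=\phi+\sqrt\phi<\phi^3,\qquad\zeta+\zeta^{-1}=2\phi.$$

### 6.4. Zero energy

By (2.3), $\jmath[k,p,w]=[-k,-p,w]$, with conjugacy $D$. So $\jmath$ has exactly two fixed points on $\mathcal M$. They are the class $m_0=[0,0,1]$ of the zero-energy AM action $A$, and $\iota m_0$. The derivative of $\jmath$ at $m_0$ is $-1$.

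The map $g=\iota\jmath R^3$ permutes these two points. Since $\rho(A)=1/4$, equation (2.5) gives $\rho(gA)\equiv-1/4$. Thus $g$ fixes $m_0$, and $\det\Psi=-1$. In particular, $m_0$ is the periodic point in Theorem 1.4. On $\mathcal M$ we have $g^2=R^6$, and $\det dg=-\phi^3$ at $m_0$.

Modulo $\Gamma$, the base maps of $g,\mathsf s,\jmath$ are $\alpha^3x+\alpha^2/2$, $-x$, and $x+1/2$. They commute. The fixed points of $g^2$ form the four cosets $u/4+\frac12\Gamma$ with $u=0,1,\alpha,\alpha^2$, each having four points. On the coset $u$, the three maps are the translations by $\alpha^2(u+1)/2$, $u/2$, and $1/2$. This gives the following description.

- The coset $u=0$ is a single orbit. Let $y_0$ be the value of $y_x(g^2)$ on it.
- The coset $u=1$ is the fixed point set of both $g$ and $g\mathsf s\jmath$. At the two points $\pm1/4$, the return matrix of $\mathsf s\jmath$ is $\pm A_\alpha(1/4)^{-1}SD=\pm\mathbf 1$. So $g$ and $g\mathsf s\jmath$ share a value $y_1$ there. At the two points $\alpha/2\pm1/4$, it is $\pm SD=\pm J$. The return matrices of $g$ and $g\mathsf s\jmath$ have determinant $-1$ and commute with $J$ up to sign. So they anticommute with $J$, they are traceless, and $y=2$.
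- The cosets $u=\alpha^2$ and $u=\alpha$ are single orbits. They are the fixed point sets of $g\jmath$ and $g\mathsf s$, respectively. Let $y_2$ and $y_3$ be the corresponding values.

With $\tau=\tau(g)$, the formula (6.1) for $g$, $g\mathsf s\jmath$, $g\jmath$, $g\mathsf s$ reads
$$\tau+2\phi^3=\phi^2y_1,\qquad\tau=\phi y_1,\qquad 2\phi^3-\tau=2\phi^2(y_2-1),\qquad\tau=2\phi(1-y_3).$$
Hence $\tau=2\phi^4$, $y_1=2\phi^3$, $y_2=0$, and $y_3=-2\phi$. This proves the second statement of Theorem 1.4. For $g^2$ we get
$$\tau^2+2\phi^3+2\phi^6=\tfrac14\phi^3\bigl[4(1-y_0)+6+2(y_1^2-1)+4(y_2^2-1)+4(y_3^2-1)\bigr],$$
so $y_0=-2\phi^3$. Up to a common sign, the return matrix of $R^6$ at $x=\alpha/2$ therefore has eigenvalues $e^{\pm\sigma}$, where
$$\cosh2\sigma=\phi^3,\qquad e^{2|\sigma|}=\zeta^2<\phi^6.\tag{6.4}$$

## 7. Proof of Theorems 1.1, 1.2 and 1.4

### 7.1. Constant scalings

We now replace the $x$-dependent conjugacies by constant matrices. Recall that $P_E$ generates the action $A^{(0,E/2,1)}$ translated by $\alpha/2$.

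**Proposition 7.1.** *Let $j$ be a multiple of 3, let $m$ be a fixed point of $R^j$, and let $M$ be its return matrix at $x=\alpha/2$. Put $\kappa=\alpha^j$, and assume that the spectral radius of $M$ is less than $\kappa^{-1/2}$.*

*(a) There is an entire action $A^*$, with $A^*_\gamma$ non-constant for $\gamma\neq0$, such that the following holds. For every admissible $A$ that is conjugate to an action on the stable manifold of $m$, there are constant real matrices $L_n$ with $L_n^{-1}L_{n+1}\to M$ and*
$$L_n^{-1}A_{\kappa^n\gamma}(\alpha/2+\kappa^nx)L_n\to A^*_\gamma(x),\tag{7.1}$$
*exponentially fast on compact sets.*

*(b) Assume in addition that $\operatorname{tr}M\ne0$ and $\det M=(-1)^j$, and that $A=A^{(0,E/2,1)}$. Then $\mathfrak R^{jn}(P_E)$ converges exponentially to a reversible fixed point of $\mathfrak R^j$, which is a constant conjugate of $A^*$. Its scaling matrix $S^je^{\sigma_jS}$ is similar to $\pm M$.*

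**Proof.** After finitely many steps, the $R^j$-orbit stays in one chart and converges to $m$ exponentially. We count steps from that time on. Translate the representatives in this chart by $\alpha/2$, and call the results $B^{(n)}\to B$. Since $(1-\kappa)\alpha/2\in\Gamma$, there are conjugacies $\Phi_n$ from $R^jB^{(n)}$ to $B^{(n+1)}$. By Lemma 2.3 they can be chosen to converge exponentially to a limit $\Phi$, with $\Phi(0)=M$.

Let $\Phi_{-1}$ be the initial conjugacy to $B^{(0)}$, which is needed only near $x=0$. The total conjugacy is
$$C_n(x)=\Phi_{-1}(\kappa^nx)\Phi_0(\kappa^{n-1}x)\cdots\Phi_{n-1}(x).$$
Put $L_n=C_n(0)$ and $G_{i,n}=\Phi_{i+1}(0)\cdots\Phi_{n-1}(0)$. Then
$$L_n^{-1}C_n(x)=\prod_{i=-1}^{n-1}G_{i,n}^{-1}\,\Phi_i(0)^{-1}\Phi_i(\kappa^{n-1-i}x)\,G_{i,n}.$$

By the assumption on $M$, the $i$-th factor is $\mathbf 1+O(\theta^{n-i})$ on compact sets, for some $\theta<1$. For fixed $n-i$ it has a limit as $i\to\infty$, from which it differs by $O(C^{n-i}\theta^i)$ if $\theta$ is close enough to 1. Splitting the product at $n-i=\delta n$, with $\delta$ small, shows that it converges exponentially. The limit $H$ is entire and depends only on $\Phi$. This proves (7.1), with $A^*_\gamma(x)=H(x+\gamma)B_\gamma(x)H(x)^{-1}$.

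From (7.1) we get $R^jA^*=MA^*M^{-1}$. If $A^*_\gamma$ were constant for some $\gamma\ne0$, then $A^*_{\kappa\gamma}$ would be constant too. So $A^*$ would be constant on a subgroup of finite index, and its growth rate would not depend on $\operatorname{Im}x$. This contradicts (2.1).

For (b), denote the left hand side of (7.1) by $\tilde A^{(n)}_\gamma(x)$. The involutions $S_n=L_n^{-1}SL_n$ satisfy
$$S_n\tilde A^{(n)}_\gamma(x)=\tilde A^{(n)}_{-\gamma}(-x)S_n,\qquad\gamma=1,\alpha .$$
So the limiting linear equations have a nonzero constant solution. Every such solution is invertible, because its kernel is invariant. Hence the complex solution space is one-dimensional. As $\det S_n=-1$, it follows that $\pm S_n$ converges exponentially to an involution $S_*$, for suitable signs.

The matrix $M$ commutes or anticommutes with $S_*$, and $\operatorname{tr}M\ne0$ excludes the second case. Thus the signs are eventually constant. After multiplying $L_n$ on the right by an exponentially convergent sequence, we may assume that $L_n$ commutes with $S$ and has determinant $(-1)^{jn}$. Then $L_n=\pm S^{jn}e^{s_nS}$.

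Under conjugation by $e^{sS}$, the normalizing integral in Section 1 has the form $c_0+c_1e^{4s}+c_2e^{-4s}$. Here $c_1,c_2>0$ by Lemma 2.1. So the minimizer is unique and depends smoothly on the pair. A further exponentially convergent correction of $s_n$ therefore turns $\tilde A^{(n)}$ into $\mathfrak R^{jn}(P_E)$. The remaining claims follow by continuity, with $\sigma_j=\lim(s_{n+1}-s_n)$. ∎

The assumption on $M$ is not automatic. By (6.3), the analogous inequality fails for $m_*$ at $x=0$. This is why Theorem 1.3 is stated modulo $x$-dependent conjugacies.

### 7.2. Proof of Theorem 1.1

The rotation number at $E_*$ is zero. By Theorem 1.3, the AM action lies on the stable manifold of $m_*$. Section 6.3 shows that Proposition 7.1 applies with $j=3$, and that $e^{2\sigma_3}=\zeta^{\pm1}$. It remains to determine the sign.

For $N\ge2$, the transfer matrix over $N$ sites has the form $M_N=\left[\begin{smallmatrix}a&-b\\c&-d\end{smallmatrix}\right]$. Here $a,b,c,d$ are determinants of restrictions of $E_*-H$ to intervals, where $H$ is the AM operator. So they are nonnegative. Since $bc-ad=1$,
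$$(1,1)\,M_N\,(1,-1)^\top=a+b+c+d\ge2 .$$
Conjugation by $L_n$ multiplies this quantity by $\pm e^{-2s_n}$. One of the two matrices $A_{\pm\kappa^n}$ is of the form $M_N$, and both remain bounded after this conjugation. So $s_n$ is bounded below. Hence $\sigma_3\ge0$ and $e^{2\sigma_3}=\zeta$. ∎

By Proposition 7.1(a), every simply critical map with $\rho\in\Gamma$ has the same limit $P_*$, after a translation of $x$ and with suitable constant scalings.

### 7.3. Proof of Theorem 1.2

The first statement follows from (6.4) and Proposition 7.1.

The energies $E\in\Sigma$ with $E<E_*$ and $\rho\in\Gamma$ accumulate at $E_*$. By Theorem 1.3, their actions lie on the stable manifold of $m_*$. Take such an $E$ very close to $E_*$. After a fixed large number of steps, the orbit is close to $m_*$, but by transversality it is not on the local stable manifold of $m_*$. Its own local stable manifold then crosses the unstable manifold of $m_*$ at a transversal homoclinic point.

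By shadowing, $R^3$ has periodic orbits of arbitrarily large minimal period $N$ that spend all but a bounded number of steps in a prescribed neighborhood of $m_*$. Their return matrices at $\alpha/2$ are products of $N$ uniformly bounded factors. All but a bounded number of these factors are close to the return matrix for $m_*$. So the squared norm of the product is at most $C(\zeta+\delta)^N$, where $\delta$ is small with the neighborhood. This is less than $\phi^{3N}$ for large $N$.

The square or the fourth power of the return matrix has determinant 1 and nonzero trace. So the assumptions on $M$ in Proposition 7.1 hold with $j=6N$ or $j=12N$. By Theorem 1.3(b), the corresponding stable manifold contains an AM action. The resulting periodic orbits of $\mathfrak R$ are infinite in number, because their periods in $\mathcal M$ are unbounded. ∎

### 7.4. Proof of Theorem 1.4

The eigenvalues were found in Section 6. A smooth saddle in dimension two is $C^1$ linearizable [1]. The curve $m(E)=[0,E/2,1]$ crosses the stable manifold of $m_*$ transversally at $E_*$. It follows that
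$$R^nm(E_*+\mu^{-n}t)\to W(t),$$
in the $C^1$ sense on compact intervals. Here $W$ is a regular parametrization of the unstable manifold of $m_*$, with $RW(t)=W(\mu t)$.

Put $\Sigma_*=W^{-1}(K)$, so that $\mu\Sigma_*=\Sigma_*$. Since $K$ is closed, all accumulation points of the sets $\mu^n(\Sigma-E_*)$ lie in $\Sigma_*$. Conversely, at each $t\in\Sigma_*$ the curve $W$ crosses a stable manifold transversally. The approximating curves cross it nearby, so $t$ is a limit of points in $\mu^n(\Sigma-E_*)$. This proves convergence to $\Sigma_*$.

In particular, $W(t)\notin K$ for $t>0$. The function $L$ is continuous and positive off $K$. By (2.5),
$$\phi^nL(E_*+\mu^{-n}t)\to L(W(t))>0,$$
uniformly for $1\le t\le\mu$. This is the claimed formula, with $c(\log t)=L(W(t))\,t^{-\log\phi/\log\mu}$. ∎
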